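# The 7/10 law for diffusion in a slowly varying two-dimensional random flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a particle carried, without molecular diffusion, by a planar incompressible flow. The stream function interpolates independent heights on the triangular lattice, each resampled at rate $\omega$. We show that the particle is diffusive, with effective diffusivity $\omega^{3/10+o(1)}$ as $\omega\downarrow0$. This proves, for this flow, the Kubo-number exponent $7/10$ predicted by Gruzinov, Isichenko and Kalda in 1990. Both bounds follow from one resistance estimate for a network of long streamlines, obtained by Russo-Seymour-Welsh gluing. The estimate gives the lower bound directly and the upper bound through planar duality.

## 1. Introduction

Let $\mathbb T$ be the triangular lattice with unit edges, and let $\xi(s)=\{\xi_y(s)\}_{y\in\mathbb T}$ be independent heights, uniform on $[-1,1]$. Each height is replaced by a fresh sample at the rings of its own Poisson clock of rate $\omega\in(0,1]$. Let $\psi_s$ be affine on every face and equal to $\xi_y(s)$ at $y$. We study the solution of
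$$\dot X_s=b_s(X_s),\qquad b_s:=\nabla^\perp\psi_s, \tag{1.1}$$
with $X_0$ uniform in a fundamental domain of $\mathbb T$ and independent of the heights. The velocity is bounded, centered and divergence free. Its correlation length is of order one and its correlation time is $1/\omega$. Our main result is:

**Theorem 1.1.** *The limit $D(\omega):=\lim_{s\to\infty}\mathbb E|X_s|^2/(4s)$ exists. For each $\delta>0$ and all sufficiently small $\omega$,*
$$\omega^{3/10+\delta}\le D(\omega)\le\omega^{3/10-\delta}. \tag{1.2}$$

In terms of the Kubo number $\mathrm{Ku}=1/\omega$, this reads $D/\omega=\mathrm{Ku}^{7/10+o(1)}$. The same constant governs the scaling limit:

**Theorem 1.2.** *For each $\omega$, the process $(n^{-1/2}X_{ns})_{s\ge0}$ converges in law, as $n\to\infty$, to Brownian motion with covariance $2D(\omega)\,\mathrm{Id}$.*

The exponent comes from percolation. A streamline of diameter $L$ has length about $L^{7/4}$, and about $L^{3/4}$ sites can reconnect it macroscopically. The time needed to traverse it equals its lifetime when $L=\omega^{-2/5}$. Streamlines of this size occupy a range of levels of width $L^{-3/4}=\omega^{3/10}$. The main work is to show that each such level conducts like a network of resistance $L^{o(1)}$ per square; see Proposition 4.3.

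### 1.1 Background and related work

Equation (1.1) describes guiding centers in a turbulent magnetized plasma. Closure approximations suggest Bohm scaling, in which $D$ stays of order one as $\omega\downarrow0$ [TM]. Gruzinov, Isichenko and Kalda [GIK] argued that trapping on closed streamlines leads instead to (1.2); see the review [I]. Simulations support their exponent [RM], although the value $2/3$ has been proposed in place of $7/10$ [M].

Central limit theorems for Markovian flows with a spectral gap are well developed [FK, KLO], and Theorem 1.2 is a routine adaptation of that theory. The theory gives $D=O(1/\omega)$. To our knowledge, even $D\to0$ had not been proved for flows of this kind. The closest mathematical work is that of Fannjiang and Papanicolaou [FP] on a different problem, namely steady flows with small molecular diffusion. They derive its exponent from variational principles, assuming hypotheses on the geometry of level lines.

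Our percolation inputs are the arm exponents [SW, DGLZ], Kesten's near-critical theory [Ke, N], and the sharp noise sensitivity theorem of Garban, Pete and Schramm [GPS1].

### 1.2 A word on proof strategy

The plan comes from Biskup, Ding and Goswami [BDG], who treat the random walk driven by the planar Gaussian free field. They bound resistances from above by gluing families of crossings, using a series law and the FKG inequality. Planar duality then turns these bounds into bounds in the opposite direction.

Here the potential is the harmonic coordinate $u$ of the particle, and its energy is $D$. We first show that $u$ varies little along streamlines slightly smaller than $L$. Distinct streamlines never cross, so they cannot be glued within one configuration. We therefore freeze all heights outside a sparse random set and glue streamlines from different completions of the frozen data. Noise sensitivity provides the crossings, playing the part of Gaussian concentration in [BDG]. Conditional crossing probabilities of this type appear in [AGMT].

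The resulting bound on the coarse gradient of $u$ forces $D$ to be at least $\omega^{3/10+o(1)}$. On the other hand, $D$ is also a mean current. In the plane, the current along a level set is the rotated gradient of an indicator function, so it is controlled by the same coarse gradient. This gives the matching upper bound.

### 1.3 Discussion and future directions

We do not remove the $o(1)$ from the exponent, although we expect $D\asymp\omega^{3/10}$. The proof uses the exact exponents of the triangular lattice and the independence of the updates. It does not cover smooth Gaussian stream functions or deterministic time dependence.

**Conventions.** We write $a\lesssim a'$ for $a\le Ca'$. From Section 3 on, $\omega$ is small and $L$ is a perfect square with $L\asymp\omega^{-2/5}$. We write $a\prec a'$ for $a\le L^{o(1)}a'$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(L^{-A})$ for every $A$. Estimates are uniform over the levels considered.

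## 2. The harmonic coordinate

### 2.1 Dissipation and the invariance principle

Between rings, the particle follows a polygonal level line at bounded speed. This motion preserves area and almost surely avoids the sites. Hence $Z_s:=(X_s,\xi(s))$ is well defined and is stationary modulo lattice translations. Its time reversal is the same process with velocity $-b$.

We consider functions $F(x,\xi)$ invariant under simultaneous lattice translations. The notation $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refers to the stationary law, and $P_s$ is the semigroup. With $\xi^y$ obtained by resampling $\xi_y$, set
$$\mathcal D(F):=\tfrac12\sum_y\mathbb E\big(F(x,\xi^y)-F(x,\xi)\big)^2 .$$
The martingale representation for Poisson functionals [LP] expresses a variance as the integrated squared conditional effect of inserting one ring. By the Markov property it gives
$$\|F\|^2-\|P_sF\|^2=\mathbb E\big(F(Z_s)-P_sF(Z_0)\big)^2=2\omega\int_0^s\mathcal D(P_\sigma F)\,d\sigma. \tag{2.1}$$

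**Lemma 2.1.** *For centered $F,G$ and $s\in[1,3]$,*
$$\|F\|^2\lesssim\mathcal D(F)+\mathcal D(G)+\mathbb E\big(G(Z_s)-F(Z_0)\big)^2.$$

*Proof.* By the Efron–Stein inequality we may replace $F$ and $G$ by their averages over $\xi$, which are periodic functions of $x$. With probability at least $e^{-9}$, no vertex of the starting face $\Delta$ is resampled by time $s$. The velocity in $\Delta$ has a density bounded below on the unit disc, and $\Delta$ is convex. So the last term controls $\iint_{\Delta\times\Delta}(G(x')-F(x))^2\,dx\,dx'$.

Thus $F$ and $G$ are close to one common constant on upward faces and to another on downward faces. The points $X_0$ and $X_s$ lie in faces of different types with probability bounded below, so the two constants are close. They are small because $F$ is centered. ∎

**Proposition 2.2.** *The integral $\chi:=\int_0^\infty P_sb^{(1)}ds$ converges in $L^2$, where $b^{(1)}$ is the first component of $b$. For $u:=x_1+\chi$, the process $u(Z_s)$ is a martingale whose increments over time $s$ have variance $2Ds$. Moreover, with $D_*:=D+\omega$,*
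$$D=\langle\chi,b^{(1)}\rangle=\omega\mathcal D(\chi),\qquad\|\chi\|^2\lesssim D_*/\omega. \tag{2.2}$$

*Proof.* Let $F$ be centered and put $\delta:=\|F\|^2-\|P_3F\|^2$. By (2.1) there are $s\in[0,1]$ and $s'\in[2,3]$ with $\mathcal D(P_sF),\mathcal D(P_{s'}F)\le\delta/\omega$. Lemma 2.1, applied to $P_{s'}F$ and $P_sF$ at time $s'-s$, gives $\|P_3F\|^2\lesssim\delta/\omega$. Hence $P_s$ contracts centered functions exponentially, and $\chi$ exists.

Dynkin's formula shows that $u(Z_s)$ is a martingale with variance rate $2\langle\chi,b^{(1)}\rangle$. The representation used for (2.1) identifies this rate as $2\omega\mathcal D(\chi)$. Since $\chi\in L^2$ and the model is invariant under rotation by $\pi/3$, the limit $D$ exists and the rate equals $2D$. The last bound is Lemma 2.1 with $F=G=\chi$. ∎

### 2.2 Current and oscillation

Let $\mathcal A$ denote differentiation along the flow with the heights held fixed.

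**Lemma 2.3.** *Let $f$ be bounded, depend only on heights within a bounded distance of $x$, and be uniformly Lipschitz in time along this flow. With $g:=b^{(1)}+\mathcal Af$,*
$$D\le\langle\chi,g\rangle+|\langle f,g\rangle|+\sqrt{D\,\omega\mathcal D(f)}. \tag{2.3}$$

*Proof.* By Dynkin's formula for the reversed process, $f$ lies in the domain of the adjoint generator. Testing the equation for $\chi$ against $f$ gives $\langle b^{(1)},f\rangle=\langle\chi,\mathcal Af\rangle+\omega\mathcal D(\chi,f)$. Since $\langle\mathcal Af,f\rangle=0$, this rearranges to
$$D=\langle\chi-f,g\rangle+\omega\mathcal D(\chi,f).$$
Now apply Cauchy–Schwarz. ∎

Given $T>0$, define $m(x,\xi)\ge0$ by
$$m^2:=\mathbb E\Big[\operatorname*{ess\,sup}_{s\le T}\big(u(Z_s)-u(Z_0)\big)^2+\operatorname*{ess\,sup}_{s\le T}\big(u(x,\xi(s))-u(x,\xi)\big)^2\,\Big|\,Z_0=(x,\xi)\Big].$$
Then
$$\|m\|^2\lesssim TD. \tag{2.4}$$
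For the first term this is Doob's inequality. For the second, use the forward-backward martingale decomposition [LZ] of the reversible process $\xi(\cdot)$. It gives the bound $CT\omega\mathcal D(\chi)$.

## 3. Preliminaries on percolation and streamlines

### 3.1 Some standard estimates

Fix a level $t\in[-1,1]$ and call $y$ *open* if $\xi_y>t$. The components of $\{\psi=t\}$ are the interfaces of this percolation and are almost surely loops. An *arc* is a subpath of such a loop. The measure $d\tau:=d(\text{length})/|\nabla\psi|$ records travel time, and the $d\tau$-measure of an arc is its *duration*. The coarea formula reads
$$\int F\,dx=\int dt\int_{\{\psi=t\}}F\,d\tau. \tag{3.1}$$

Disjoint edges are at distance bounded below, so an arc meeting $N$ faces satisfies $N\lesssim1+\text{length}\lesssim1+\text{duration}$. Also, for a face $\Delta$,
$$\mathbb P\big(\Delta\text{ meets level }t\text{ and }|\nabla\psi|\le1/w\text{ on }\Delta\big)\lesssim w^{-3}, \tag{3.2}$$
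since all three heights must then be within $1/w$ of $t$. In particular, the time spent in a face has a bounded second moment.

Rectangles and distances refer to the lattice basis and its maximum norm. We write $\Lambda_\rho(z)$ for the ball of radius $\rho$, and $\Lambda_\rho:=\Lambda_\rho(0)$. Arms have alternating colors. Arm events to bounded distance are deemed to occur, and bounded changes of radii are absorbed in constants.

Let $W$ contain each site independently with probability $\varepsilon\le1/2$, independently of $\xi$. The *frozen data* are $\zeta:=(W,\xi|_{W^c})$. We use the following known facts.

* **(P1)** Two, respectively four, arms cross an annulus of radii $r<\rho$ with probability $\lesssim(r/\rho)^{1/4}$, respectively $\lesssim(r/\rho)^{5/4}$. If $\rho\ge2r$, both bounds hold with the extra factor $\exp(-c\rho|t|^{4/3})$.
* **(P2)** A fixed polygonal quad, dilated by a large $R\le|t|^{-4/3}$, has a crossing of either prescribed color with probability bounded below. This probability differs by $o(1)$ from its value at level $0$ when $R\to\infty$ and $|t|R^{3/4}\to0$.
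* **(P3)** Let $r\le|t|^{-4/3}$ be large. With probability $\gtrsim r^{-1/4}$, a given face in $\Lambda_{r/2}$ has both an open arm inside $[-r,r]\times[-r,3r]$ to its top and a closed arm inside $[-r,r]\times[-3r,r]$ to its bottom.
* **(P4)** Suppose $|t|,\varepsilon\le kr^{-3/4}$, and let sites of $W$ count as both colors. Then two arms reach distance $r$ with probability at most $C_kr^{-1/4}$.
* **(P5)** Let $O$ be the crossing event at level $0$ of a fixed polygonal quad dilated by $R$, and let $\varepsilon=kR^{-3/4}$. Then $\lim_{k\to\infty}\limsup_{R\to\infty}\operatorname{Var}\mathbb P(O\mid\zeta)=0$.

Facts (P1)–(P3) combine the up-to-constants critical estimates of [DGLZ] with arm separation, quasi-multiplicativity and the near-critical estimates of [Ke, N]. Fact (P4) is [GPS2, Lemma 8.4]; see also [BKN, Section 2.2]. Fact (P5) is sharp noise sensitivity [GPS1], because the variance is the covariance of the crossing before and after resampling $W$.

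### 3.2 Sockets, leads and hooks

Fix a large constant $M$. Let $R\le|t|^{-4/3}$ be large and set $r:=R/M$. The points $z\in10R\,\mathbb T$ are *cells*, and the *socket* of $z$ is $z+[0,R]\times[-3r,3r]$. In coordinates centered at $z$, its upper and lower *bands* are $[0,R]\times[2r,3r]$ and $[0,R]\times[-3r,-2r]$.

A face meeting level $t$ is *firm* if it has no vertex in $W$ and all its heights differ from $t$ by at least $1/4$. Its level segment is then $\zeta$-measurable and has duration bounded below. A firm face in $[0,R]\times[-r,r]$ is *live* if it has both

* an open arm inside $[0,R]\times[-r,3r]$ to the top of the socket, and
* a closed arm inside $[0,R]\times[-3r,r]$ to the bottom.

**Lemma 3.1.** *For $q:=cr^{7/4}$ with $c$ small, a socket has at least $2q$ live faces with probability at least $1-Ce^{-cM}$.*

*Proof.* Place order $M$ disjoint copies of the region in (P3) in the socket. Given the colors, a face meeting the level is firm with probability bounded below. So the number of firm faces realizing (P3) in one copy has mean $\gtrsim r^{7/4}$. By (P1), two faces at distance $d$ both do so with probability $\lesssim d^{-1/2}(d/r)^{1/4}$. The second moment is thus $\lesssim r^{7/2}$. Apply Paley–Zygmund in each copy and use independence. ∎

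A pair of *leads* for one or two sockets consists of disjoint polygonal quads $Q^+,Q^-$. We require that $Q^+$ meet each socket exactly in its upper band, and that every crossing of $Q^+$ cross that band lengthwise. The same is required of $Q^-$ and the lower bands. The leads *conduct* if $Q^+$ has an open crossing and $Q^-$ a closed one. These crossings then meet the corresponding arms of every live face.

Let $E$ say that given faces are live, or that at least $2q$ faces are live. Then
$$\mathbb P(E,\text{ the leads conduct})\ge\mathbb P(E)\,\mathbb P(\text{the leads conduct}), \tag{3.3}$$
and the same holds given $\zeta$. Indeed, fix the middle thirds of the sockets. Both events then increase in the sites of $Q^+$ and the upper thirds, and decrease in those of $Q^-$ and the lower thirds. These regions are disjoint, so the Harris–FKG inequality applies.

Next take a point $p$ on a lattice line $l$ parallel to an axis, and call one side of $l$ *ahead*. Choose a cell $z$ within $30R$ of $p$ and between $10R$ and $20R$ ahead of $l$. A *hook* is a pair of leads for $z$ of the following form. One lead runs from the socket, stays ahead of $l$ until it crosses $l$ on one side of $p$, goes around $p$ behind $l$, and ends just after crossing $l$ again. The other does the same in the opposite sense, at a larger radius.

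Either sense can be assigned to $Q^+$. We choose hooks at distance between $R$ and $100R$ from $p$, reaching at most $3R$ ahead of $z$. For given $M$, finitely many shapes suffice.

**Lemma 3.2.** *Let $J\ge1$. For each choice of the direction "ahead", let $E_z$ be events depending only on the heights and on $W$ within $CJR$ of $z$ and at most $4R$ behind $z$. Suppose $\mathbb P(E_z,\text{ the hook conducts})\ge p_1>0$ for every hook. If $d\ge JR(\log L)^2$, then w.o.p. every arc in $\Lambda_{L^2}$ of diameter at least $d$ passes through all the live faces of some cell $z$ for which $E_z$ occurs.*

*Proof.* We use an exploration argument in the spirit of [KS]. Such an arc contains a crossing of a coordinate strip of width $\lfloor d\rfloor-2$. There are polynomially many possible initial edges, so fix one. Explore the interface from it into the strip, revealing the colors of the endpoints of crossed edges, until it leaves the strip. Say open sites are on its left.

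Place lines across its way at spacing $C'JR$, with $C'$ large. Suppose the explored arc $\gamma$ has just reached one of them, $l$, for the first time, at $p$. Choose the hook in which $Q^+$ first crosses $l$ to the left of $p$. Replace the revealed sites in the hook by independent copies. Call the attempt successful if $E_z$ occurs and the hook conducts in this modified configuration. The regions used by different attempts are disjoint, so the conditional probability of success is at least $p_1$.

Assume success, and take a live face. Let $e$ be its edge joining the starting sites of its two arms. Follow the open arm and then the crossing of $Q^+$. This path must meet a revealed site, since it goes around $p$ behind $l$. Stop at the first such site and join it to $\gamma$ along a crossed edge.

The arc $\gamma$, continued by a ray straight ahead from $p$, divides the half-plane beyond the initial line into a left and a right part. Our path crosses $l$ in the left part and then meets neither $\gamma$ nor the ray until it stops. It therefore arrives on the left of $\gamma$, so its last site is open in the true configuration. Similarly, the closed arm extends to a closed path arriving on the right of $\gamma$.

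After loop erasure, these two paths, the edge $e$ and a piece of $\gamma$ form a Jordan curve around $p$. This curve meets neither the initial line nor the next line. The interface can leave its interior only through $e$, and so passes through the live face. Finally, there are $\gtrsim(\log L)^2$ attempts. ∎

### 3.3 Regular configurations

**Lemma 3.3.** *There is $K=L^{o(1)}$ with $K\ge(\log L)^{10}$ such that, for each $t$, the following hold w.o.p. in $\Lambda_{L^2}$.*

* **(N1)** *Every ball of radius $\rho\ge1$ contains at most $K\rho^{7/4}$ sites with two arms to distance $\rho$, and at most $K\rho^{3/4}$ sites with four.*
* **(N2)** *Every arc satisfies $\mathrm{diam}^{7/4}\le K\cdot\mathrm{length}$.*
* **(N3)** *Let $w\le L^2$. If $|\nabla\psi|\ge1/w$ on the level set within a connected union of $N$ faces, then that part of the level set has duration at most $K(N+w)$.*

*Proof.* For (N1) we use the standard moment method (cf. [Ki]). Let $\alpha$ be $1/4$ or $5/4$. Take sites $y_1,\dots,y_j$ in the ball, and let $d_i$ be the distance from $y_i$ to the earlier sites, truncated to $[1,\rho]$. Remove from $[1,\rho]$ all radii within a factor $10$ of a mutual distance. On each of the $O(j^2)$ remaining intervals of radii, the sites form well separated clusters. Draw the corresponding annulus around the first site of each cluster.

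These annuli are disjoint. By (P1), all $j$ sites have the required arms with probability at most $C_j\prod_id_i^{-\alpha}$. The $j$-th moment of the count is thus at most $C_j\rho^{j(2-\alpha)}$. This proves (N1) with $K=L^a$ for every $a>0$, and a diagonal argument gives $K=L^{o(1)}$.

For (N2), consider diameters of dyadic order $d$. The claim is trivial for $d\le(\log L)^5$. By (P1), no such arc exists if $d>(\log L)^2|t|^{-4/3}$. Otherwise take $R=d/(\log L)^4$, $J=1$ and $\varepsilon=0$, and let $E_z$ say that $z$ has at least $2q$ live faces. Lemma 3.2 applies, by Lemma 3.1, (3.3) and (P2). It shows that the arc meets $\gtrsim R^{7/4}$ faces.

For (N3), let $v\le L^2$ be dyadic. By (3.2) and finite-range dependence, w.o.p. each ball of radius $v$ contains at most $(\log L)^2$ faces that meet the level and have $|\nabla\psi|\le1/v$. A connected union of $N$ faces is covered by $O(1+N/v)$ such balls. Summing over $v\le w$ gives duration $\lesssim(\log L)^3(N+w)$. ∎

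We now fix the scales
$$\ell:=L/K^4,\qquad T:=K^3\ell^{7/4},\qquad h:=(K/\ell)^{3/4},\qquad B:=L^{3/2}.$$
Thus $T=L^{7/4+o(1)}$ and $h=\omega^{3/10+o(1)}$.

Call $\xi$ *regular* at level $t$ if (N1)–(N3) hold and $|\nabla\psi|\ge\ell^{-7/4}$ on the level set in $\Lambda_{3B}$. For arcs in that box, regularity gives
$$\mathrm{diam}\le\ell\ \Rightarrow\ \mathrm{duration}\lesssim T/K,\qquad\quad\mathrm{duration}\le T\ \Rightarrow\ \mathrm{diam}\lesssim K^{16/7}\ell=o(L). \tag{3.4}$$
The first implication uses (N1) and (N3). The second uses only (N2).

Call $\xi$ *stable* if the dynamics started from $\xi$ stays regular throughout $[0,T]$ with probability at least $0.9$. By stationarity and a union bound over rings, (N1)–(N3) hold w.o.p. throughout $[0,T]$. Hence (3.2) and Markov's inequality give
$$\mathbb P(\xi\text{ is not stable})\lesssim B^2(1+\omega T)\,\ell^{-21/4}\prec L^{-9/4}. \tag{3.5}$$

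Let $H_y$ be the union of the six faces at $y$. The *branches at $y$* are the maximal arcs outside $H_y$ of the loops that enter $H_y$. They do not depend on $\xi_y$. If two distinct branches reach distance $\rho$, then $y$ has four arms to distance $\rho$.

Call $y$ *critical* for points $x,x'$ if it has four arms to distance $\min(|y-x|,|y-x'|)$. This holds whenever one of the points is in $H_y$ or the two lie on distinct branches at $y$. Summing (N1) over dyadic distances gives, for $\rho\ge1$,
$$\#\{y\in\Lambda_\rho(x)\colon y\text{ is critical for }x,x'\}\lesssim K\rho^{3/4}. \tag{3.6}$$

## 4. A RSW result for the network of streamlines

### 4.1 Voltage along one streamline

**Proposition 4.1.** *For almost every $t$, the following holds almost surely on the event that $\xi$ is stable. For $d\tau\otimes d\tau$-almost all $x,x'\in\Lambda_{2B}$ joined by an arc of diameter at most $\ell$,*
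$$|u(x,\xi)-u(x',\xi)|\le2m(x,\xi)+2m(x',\xi). \tag{4.1}$$

*Proof.* Say the arc runs from $x$ to $x'$, and start the particle at $(x,\xi)$. We show that it reaches $x'$ by time $T$ with probability at least $3/4$.

Let $\tau_s$ be the duration, in $\xi(s)$, of the arc from $X_s$ to $x'$. Declare *failure*, and set $\tau_s=T$, if this arc ceases to exist, if its duration exceeds $T$, or if a vertex of the face containing $X_s$ or $x'$ is resampled. Let $\sigma$ be the first time of arrival, failure or loss of regularity.

Between rings, $\tau_s$ decreases at unit rate. We bound its upward jumps before $\sigma$. The current arc $\alpha$ meets $O(T)$ faces and has diameter at most $\rho_*:=CK^{16/7}\ell$. Only sites $y$ with $H_y\cap\alpha\ne\emptyset$ matter.

*Critical sites.* By (3.6), there are $O(K\rho_*^{3/4})$ sites critical for $X_s,x'$. Each causes a jump of at most $T$.

If $y$ is not critical, then $X_s$ and $x'$ lie on one branch, which reaches farther from $y$ than the others. After resampling $y$, the new arc is contained in the union of $\alpha$, $H_y$ and the other branches.

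*Time in $H_y$.* The new gradient on a face of $H_y$ is at least the difference between the new height and a neighboring one. So the new time in $H_y$, capped at $T$, has mean $O(\log T)$. The total over $y$ is $O(T\log T)$.

*Time on other branches.* Fix a dyadic $\rho\le\rho_*$, and consider the other branches whose maximal distance from their site $y$ is of order $\rho$. Such a site has four arms to distance $\rho$. By (N2), $\alpha$ is covered by $O(KT\rho^{-7/4})$ balls of radius $\rho$. By (N1), these branches therefore occupy $O(K^2T)$ faces altogether.

Together with $\alpha$ and the hexagons they form a connected set, so (N3) bounds their duration by $O(K^3T)$. By (N1) again, each face is counted for $O(K\rho^{3/4})$ sites $y$.

Summing over $\rho$, the upward drift of $\tau_s$ is at most
$$C\omega K^4T\rho_*^{3/4}\lesssim\omega K^9\ell^{5/2}\lesssim1/K.$$
So $\tau_s+s/2$, stopped at $\sigma$, is a supermartingale. By (3.4), $\tau_0\lesssim T/K$. Failure and $\{\sigma>T\}$ thus have probability $O(1/K)$, and stability gives arrival by time $T$ with probability at least $3/4$.

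On arrival,
$$u(x,\xi)-u(x',\xi)=\big[u(Z_0)-u(Z_\sigma)\big]+\big[u(x',\xi(\sigma))-u(x',\xi)\big].$$
For almost all pairs, the brackets are bounded by the essential suprema in the definitions of $m(x,\xi)$ and $m(x',\xi)$. To see this, fix the history of the heights. On arrival, $dx\,d\tau(x')=dx\,d\sigma=dx'\,d\sigma$, because the face of $x'$ is unchanged and the flow preserves area. Exceptional times therefore affect only a null set of pairs.

By Chebyshev's inequality, each supremum exceeds twice the corresponding value of $m$ with probability at most $1/4$. So arrival and both bounds occur together with positive probability, which proves (4.1). ∎

### 4.2 Gluing across configurations

Let $|t|\le h$, and set $R:=\ell/K^3$ and $\varepsilon:=kR^{-3/4}$. Note that $|t|R^{3/4}\to0$. The constants $M$, $k$ and $c_0$ are chosen below, in this order.

A face is a *port* if $\mathbb P(\text{it is live}\mid\zeta)\ge c_0$. A cell is *rich* if it has at least $q$ ports. Join cells that are adjacent along an axis by a *bond*, obtaining a square lattice. For each bond, fix leads for its two sockets lying within $3R$ of the bond.

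By (P2), each lead has its required crossing with probability at least some $2c_1$ depending only on $M$. A bond is *good* if both its cells are rich and both crossing probabilities given $\zeta$ are at least $c_1$. A *core* cell is one joined by good bonds to a cell $K$ steps away. All these notions depend only on $\zeta$.

**Proposition 4.2.** *The constants can be chosen so that:*

1. *Two ports in the two cells of a good bond lie on a common arc of diameter $O(R)$ with probability at least $c_0^2c_1^2$ given $\zeta$.*
2. *W.o.p., for all $z\in\Lambda_B$, the box $\Lambda_L(z)$ contains a core cell, and any two core cells in $\Lambda_{4L}(z)$ are joined by good bonds in $\Lambda_{9L}(z)$.*
3. *W.o.p., every arc in $\Lambda_{2B}$ of diameter at least $\ell/2$ passes through at least $q$ ports of one core cell.*

*Proof.* (1) The two sockets are independent given $\zeta$. By (3.3), both faces are live and the leads conduct with the stated probability. An open path, a closed path and one edge from each face then form a Jordan curve of diameter $O(R)$. Only those two edges of the curve meet the level set. The level line entering through one must leave through the other.

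(2) A face that is live with positive probability given $\zeta$ has the arms described in (P4). Hence
$$\mathbb P(\text{it is live but not a port})\le c_0C_kr^{-1/4}.$$
By Markov's inequality,
$$\mathbb P(\text{a socket has more than }q\text{ live faces that are not ports})\le c_0C_{k,M}. \tag{4.2}$$
Take $M$ large in Lemma 3.1. Then take $k$ large, so that by (P2) and (P5) the conditional crossing probabilities are rarely below $c_1$. Finally take $c_0$ small in (4.2). Bonds are now good with probability as close to one as we wish, and their range of dependence is an absolute constant.

By the Peierls argument, w.o.p. there is no dual path of bad bonds of length $K/10$ in $\Lambda_{2B}$. Planar duality gives (2). The same argument shows that, with probability at least $1/2$, a cell $z'$ is joined to a cell $2K$ steps away without using cells behind $z'$.

(3) Let $z'$ be the cell one step ahead of $z$. Let $E_z$ require that:

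* $z$ has at least $2q$ live faces, and $z'$ has the connection just described;
* at most $q$ live faces of $z$ fail to be ports, and both leads of the bond $zz'$ have conditional crossing probability at least $c_1$.

The connection from $z'$ is independent of the socket of $z$ and of its hook. By (3.3), the first requirement holds and the hook conducts with probability at least some $2p_1$ depending only on $M$. Increasing $k$ and then decreasing $c_0$, we make the second requirement fail with probability at most $p_1$.

On $E_z$, the cell $z$ is a core cell with at least $q$ live ports. Apply Lemma 3.2 with $J=K$. ∎

### 4.3 The resistance estimate

Define
$$U:=\mathbb E[u\mid\zeta],\qquad n:=|u-U|+2m+L^{-3/8}|U-x_1|.$$
Let $e(t)$ be the mean of $\int n^2d\tau$ at level $t$ per unit area. The Efron–Stein inequality on the sites of $W$ gives $\mathbb E(u-U)^2\le\varepsilon\mathcal D(\chi)=\varepsilon D/\omega$. Together with (2.2), (2.4) and (3.1), this yields
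$$\int e(t)\,dt=\mathbb E\,n^2\prec L^{7/4}D_*. \tag{4.3}$$

**Proposition 4.3.** *For almost every $|t|\le h$ there is an event $\mathcal G_t$ with $\mathbb P(\mathcal G_t^c)\le L^{-2}$, and there are random variables $v_z$ and $\nu_z\ge0$, indexed by $z\in L\mathbb T\cap\Lambda_B$, such that*
$$\mathbb E\nu_z^2\prec L^{1/4}e(t),\qquad\int_{\Lambda_{2L}(z)}n^2d\tau\le L^{7/4}\nu_z^2. \tag{4.4}$$
*On $\mathcal G_t$ the configuration is regular, and:*

1. *$|v_z-v_{z'}|\le\nu_z$ for neighbors $z,z'$ in $L\mathbb T\cap\Lambda_B$.*
2. *$|v_z-z_1|\le CL+L^{3/8}\nu_z$.*
3. *$|u(x)-v_z|\le n(x)+\nu_z$ for $d\tau$-almost every $x\in\Lambda_{2L}(z)$ lying on a loop of diameter at least $\ell$.*

*Proof.* Let $\mathcal G_t$ be the event that $\xi$ is stable, that parts (2) and (3) of Proposition 4.2 hold, and that $\mathbb P(\xi\text{ is not stable}\mid\zeta)\le c_0^2c_1^2/2$. Its probability is as claimed, by (3.5) and Markov's inequality.

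For a port $\Delta$, let $U_\Delta$ and $n_\Delta$ be the $d\tau$-averages of $U$ and $n$ over its segment, and put $N_\Delta:=n_\Delta+\mathbb E[n_\Delta\mid\zeta]$. Let $\Delta,\Delta'$ be ports at the two ends of a good bond. With probability bounded below given $\zeta$, the configuration is stable and they lie on a common arc of diameter at most $\ell$. In that case (4.1) gives $|U_\Delta-U_{\Delta'}|\le n_\Delta+n_{\Delta'}$. The left side is $\zeta$-measurable, so taking conditional expectations gives
$$|U_\Delta-U_{\Delta'}|\lesssim N_\Delta+N_{\Delta'}. \tag{4.5}$$

Let $\mathcal E_z$ be the sum of $\int_{\Lambda_{10L}(z)}n^2d\tau$ and its conditional expectation given $\zeta$. Then $\mathbb E\mathcal E_z\lesssim L^2e(t)$. Ports are firm, so $\sum_\Delta N_\Delta^2\lesssim\mathcal E_z$, where the sum is over ports in this box. Hence any $q$ of them include one with $N_\Delta^2\lesssim\mathcal E_z/q$. This is the parallel law.

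In each rich cell select a port minimizing $N_\Delta$. Let $v_z$ be the value of $U_\Delta$ at the selected port of a core cell in $\Lambda_L(z)$. Set
$$\nu_z:=C(L/R)^2(\mathcal E_z/q)^{1/2}.$$
Since $L/R=L^{o(1)}$ and $q=L^{7/4-o(1)}$, this satisfies (4.4).

A simple path of good bonds in $\Lambda_{9L}(z)$ has $O((L/R)^2)$ steps. Adding (4.5) along it, which is the series law, proves (1). Part (2) follows from the last term in the definition of $n$.

For (3), take an arc of diameter $\ell/2$ starting at $x$. It passes through at least $q$ ports of a core cell, and one of them, $\Delta$, has $N_\Delta^2\lesssim\mathcal E_z/q$. By (4.1), $|u(x)-U_\Delta|\le n(x)+n_\Delta$. Use (4.5) to pass from $\Delta$ to the selected port across a good bond, and continue along good bonds to the port defining $v_z$. ∎

## 5. Diffusivity computations

### 5.1 Averaging along streamlines

Hold the heights fixed, and let $\Gamma(x)$ be the set traced by the flow from $x$ during time $T$. Write $|\Gamma|$ for its duration and $V(x)$ for its barycenter with respect to $d\tau$. Call a loop *long* if its duration exceeds $T$.

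The function $f:=V_1-x_1$ satisfies the hypotheses of Lemma 2.3. On loops that are not long, $V$ is constant and $g=0$. On long loops,
$$g(x)=\frac1T\int_{\Gamma(x)}dy_1. \tag{5.1}$$
Thus $g$ is always bounded, and $|g|\prec L^{-3/4}$ under (N2).

**Lemma 5.1.** *We have $\omega\mathcal D(f)\prec h$ and $|\langle f,g\rangle|\prec h$.*

*Proof.* By (3.1), (3.2) and Cauchy–Schwarz, (N1) and (N2) also hold w.o.p. at the random level $\psi(x)$. All quantities below are polynomially bounded, so we may assume these properties. By (N2) and (3.4),
$$(\mathrm{diam}\,\Gamma)^2\prec L^{1/4}|\Gamma|. \tag{5.2}$$

If two faces at distance $d$ lie on one loop, each has two arms to distance $d/3$. Starting the arms a few steps away makes these events independent of the times spent in the two faces. So (3.1), (3.2) and (P1) give
$$\mathbb E|\Gamma|\lesssim1+\sum_{d=1}^{L}d\cdot d^{-1/2}\int e^{-cd|t|^{4/3}}dt\lesssim L^{3/4}. \tag{5.3}$$
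Hence $|\langle f,g\rangle|\lesssim\mathbb E(\mathrm{diam}\,\Gamma)^2/T\prec L^{-3/4}$.

Now resample $y$, producing $\Gamma'$ and $V'$. Nothing changes unless $\Gamma$ meets $H_y$. In that case, let $\beta$ be the branch at $y$ containing $x$, with $\beta=\emptyset$ if $x\in H_y$. Put $a_y:=|\Gamma\setminus\beta|$ and $a_y':=|\Gamma'\setminus\beta|$. If $\Gamma$ misses $H_y$, set both to zero.

The sets $\Gamma\cap\beta$ and $\Gamma'\cap\beta$ are nested, because $\beta$ is traversed in the same order in both configurations. If the second is strictly smaller, then $|\Gamma'|=T\ge|\Gamma|$, so their durations differ by at most $a_y'$. The other case is symmetric. The time measures of $\Gamma$ and $\Gamma'$ therefore differ by at most $2(a_y+a_y')$ in total variation. By (5.2),
$$|V-V'|^2\lesssim\mathrm{diam}(\Gamma\cup\Gamma')^2\,\frac{a_y+a_y'}{\max(|\Gamma|,|\Gamma'|)}\prec L^{1/4}(a_y+a_y').$$

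A point $x'\in\Gamma$ contributes to $a_y$ only if $y\in\Lambda_L(x)$ is critical for $x,x'$. So (3.6) gives $\sum_ya_y\prec L^{3/4}|\Gamma|$. By exchangeability, $a_y'$ has the law of $a_y$. Hence $\mathcal D(f)\prec L\,\mathbb E|\Gamma|\lesssim L^{7/4}$, and $\omega L^{7/4}\asymp L^{-3/4}$. ∎

### 5.2 Bounding the current by duality

On a regular configuration, long loops have diameter greater than $\ell$, by (3.4). By (N1) they occupy $\prec L^{7/4}$ faces in a box of size $O(L)$. Adding a grid of mesh $\ell/4$ makes these faces connected, so (N3) gives
$$\int_{\Lambda_{2L}(z)}\mathbf 1_{\text{long}}\,d\tau\prec L^{7/4},\qquad\int_{\Lambda_{2L}(z)}|g|\,d\tau\prec L,\qquad\int_{\Lambda_{2L}(z)}g^2d\tau\prec L^{1/4}. \tag{5.4}$$

**Lemma 5.2.** *Let $\xi$ be regular at level $t$. Let $\varphi$ be Lipschitz and supported in $\Lambda_B$, and let $\lambda_z$ be its Lipschitz constant on $\Lambda_{3L}(z)$. Then*
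$$\Big|\int\varphi g\,d\tau\Big|\prec L^2\sum_{z\in L\mathbb T}\lambda_z.$$

*Proof.* The oriented level set is the boundary of $\{\psi>t\}$. By Green's formula,
$$\sum_{\text{all loops}}\oint\varphi\,dy_1=\pm\int_{\{\psi>t\}}\partial_2\varphi,$$
which obeys the stated bound.

A loop that is not long has diameter at most $L$. If it meets $\Lambda_L(z)$, Green's formula bounds its contribution by $C\lambda_z\,\mathrm{diam}^2$. By (N1) and (N2), the number of such loops with diameter of order $\rho\ge1$ is $\prec(L/\rho)^2$. There are $O(L^2)$ smaller ones. So these loops contribute $\prec L^2\lambda_z$, and the sum over long loops also obeys the stated bound.

On a long loop, (5.1) and Fubini's theorem give
$$\oint\varphi\,dy_1-\oint\varphi g\,d\tau=\frac1T\oint d\tau(x)\int_{\Gamma(x)}\big(\varphi(y)-\varphi(x)\big)\,dy_1.$$
By (N2), the arclength parametrization of $\Gamma(x)$ is Hölder with exponent $4/7$ and constant $O(K^{4/7})$. Its length is $O(T)$. Since $4/7>1/2$, Young's estimate for Stieltjes integrals [Y] bounds the inner integral by
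$$C\lambda_z(KT)^{8/7}\prec\lambda_zL^2\qquad\text{for }x\in\Lambda_L(z).$$
The first bound in (5.4) completes the proof. ∎

**Proposition 5.3.** *We have $|\langle\chi,g\rangle|\prec h+\sqrt{hD_*}$.*

*Proof.* Let $\theta$ be the piecewise affine hat function of the lattice $B\mathbb T$ at the origin. Its translates by $\mathbb T$ sum to $B^2$. Hence, for a constant $c$,
$$\langle\chi,g\rangle=cB^{-2}\int dt\ \mathbb E\int\theta\chi g\,d\tau. \tag{5.5}$$

*Levels $|t|>h$.* Let $\mathcal G_t$ be the event that $\xi$ is regular and $\Lambda_{3B}$ contains no arc of diameter $\ell$. By (P1) and (3.5), $\mathbb P(\mathcal G_t^c)\le L^{-2}$. On $\mathcal G_t$ we have $\theta g=0$ at level $t$.

*Exceptional events.* For any $t$, put $Y:=B^{-2}\int\theta\,d\tau$. By (3.2) and finite-range dependence, $\mathbb EY\lesssim1$ and $\operatorname{Var}Y\lesssim B^{-2}$. So $\mathbb E[Y;\mathcal G_t^c]\lesssim L^{-2}$. Also $|g|\prec L^{-3/4}$ w.o.p., and $g$ is always bounded. By Cauchy–Schwarz and (2.2), the events $\mathcal G_t^c$ contribute to (5.5) an amount
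$$\prec\|\chi\|\,L^{-7/4}\lesssim L^{-1/2}\sqrt{D_*}\le\sqrt{hD_*}.$$

*Levels $|t|\le h$, on $\mathcal G_t$.* Let $\varphi$ be the piecewise affine interpolation on $L\mathbb T$ of the values $\theta(z)(v_z-z_1)$. The function $\theta$ changes by $O(L^{-1/2})$ between neighbors. By parts (1) and (2) of Proposition 4.3, $\varphi$ changes by $O(\nu_z+L)$ between $z$ and its neighbors. Lemma 5.2 gives
$$\Big|\int\varphi g\,d\tau\Big|\prec L\sum_z(\nu_z+L).$$

By part (3), we have $|\theta\chi-\varphi|\lesssim n+\nu_z+L$ on long loops in the triangles of $L\mathbb T$ adjacent to $z$. By (4.4), (5.4) and Cauchy–Schwarz, the integral $\int|\theta\chi-\varphi|\,|g|\,d\tau$ obeys the same bound as in the last display.

There are $O(B^2/L^2)$ indices $z$. By (4.4) and (4.3), these levels contribute to (5.5) an amount
$$\prec\int_{-h}^h\big(1+L^{-7/8}e(t)^{1/2}\big)\,dt\prec h+\sqrt{hD_*}.\qquad∎$$

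### 5.3 Proofs of the main results

*Proof of Theorem 1.1.* The limit exists by Proposition 2.2.

For the lower bound, apply Proposition 4.3 along the $B/L=L^{1/2}$ steps of $L\mathbb T$ from $0$ to $z_*:=(B,0)$. On $\mathcal G_t$, parts (1) and (2) give
$$B\le CL+L^{3/8}(\nu_0+\nu_{z_*})+\sum_z\nu_z,$$
where the sum runs along this segment. Taking expectations and using (4.4), we get $L^{7/4}\prec e(t)$ for almost every $|t|\le h$. Integrating over $t$ and using (4.3) gives $h\prec D_*$. Since $h=\omega^{3/10+o(1)}$ and $D_*=D+\omega$, it follows that $h\prec D$ and $D_*\asymp D$.

For the upper bound, insert Lemma 5.1 and Proposition 5.3 into (2.3). This gives $D\prec h+\sqrt{hD}$, and hence $D\prec h$. ∎

*Proof of Theorem 1.2.* By Proposition 2.2, each coordinate of $X_s$ is a square-integrable martingale minus a stationary $L^2$ process. The martingale has stationary increments, which are ergodic because $P_s$ contracts centered functions. The maximum of the stationary process over integer times up to $n$ is $o(\sqrt n)$ in probability, and $X$ has bounded speed. The martingale functional central limit theorem therefore applies. Invariance under rotation by $\pi/3$ makes the covariance equal to $2D\,\mathrm{Id}$. ∎
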